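\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{maintheorem}[equation]{Main Theorem}
\newtheorem{technicaltheorem}[equation]{Main Technical Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\TC}{\mathbf{TC}}
\newcommand{\TCh}{\widehat{\mathbf{TC}}}
\newcommand{\THH}{\mathbf{THH}}
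\newcommand{\Wh}{\mathit{Wh}}
\newcommand{\Sus}{\Sigma^\infty_+}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\trc}{trc}
\DeclareMathOperator*{\colim}{colim}

\title[K-theory of group rings and integral cyclic cocycles]
{Algebraic K-theory of group rings\\and integral cyclic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of L\"uck, Reich, Rognes, and Varisco on the rational injectivity of the Farrell-Jones assembly map for the connective $K$-theory of~$\IZ[G]$.
The cyclotomic trace defines a pairing between $K$-theory and integral cyclic cohomology.
For each nonzero element in the source of the assembly map, we write down a cyclic cocycle that pairs nontrivially with its image.
The proof keeps the original number theoretic hypothesis and weakens the homological one.
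In particular, the resulting injectivity theorem for Whitehead groups holds for all groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{INTRO}

High-dimensional $h$-cobordisms with fundamental group~$G$ are classified by the Whitehead group $\Wh(G)=K_1(\IZ[G])/\{\pm g\}$.
If $G$ has torsion, the first place to look for elements of this group is in the finite subgroups of~$G$, and one would like to know which of these elements survive.
The method of this paper gives the rational answer for all groups.
We write $M_\IQ=M\otimes_\IZ\IQ$.

\begin{theorem}
\label{Whitehead}
For every group~$G$ the natural map
\[
\colim_H\Wh(H)_\IQ\longrightarrow\Wh(G)_\IQ
\]
is injective.
Here $H$ runs through the finite subgroups of~$G$, and the maps in the diagram are induced by inclusions and by conjugation in~$G$.
\end{theorem}

L\"uck, Reich, Rognes, and Varisco proved this when the centralizers of the finite cyclic subgroups have finitely generated first and second homology~\cite[Theorem~1.1]{LRRV}.
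An earlier result of this kind, for a normal finite subgroup, is due to L\"uck and R{\o}rdam~\cite{LRor}.
As in~\cite{LRRV}, the statement comes from a theorem about assembly maps in all degrees, and our main purpose is to simplify the proof of that theorem.

Let $C$ be a finite cyclic subgroup of~$G$, with centralizer~$Z_GC$, normalizer~$N_GC$, and finite Weyl group $W_GC=N_GC/Z_GC$.
The Burnside ring~$A(C)$ acts on~$K_t(\IZ[C])$ by tensoring with permutation modules.
Let $\Theta_C\in A(C)_\IQ$ be the idempotent whose number of $D$-fixed points is~$1$ for $D=C$ and $0$ for every proper subgroup~$D$.
Loday's product and the multiplication $Z_GC\times C\to G$ give maps
\[
\mu_C\colon H_s(BZ_GC;\IQ)\otimes_\IQ K_t(\IZ[C])_\IQ\longrightarrow K_{s+t}(\IZ[G])_\IQ\,,
\]
which we recall in Subsection~\ref{PRODUCTS}.
Summing over the conjugacy classes~$(C)$ we obtain
\begin{equation}
\label{eq:assembly}
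\bigoplus_{(C)}\;\bigoplus_{\substack{s+t=n\\s,t\ge0}}
H_s(BZ_GC;\IQ)\otimes_{\IQ[W_GC]}\Theta_CK_t(\IZ[C])_\IQ
\longrightarrow K_n(\IZ[G])_\IQ\,.
\end{equation}
This is the rationalized Farrell-Jones assembly map, written in terms of L\"uck's equivariant Chern character~\cite{Lueck,Grunewald}, with the summands for $t=-1$ left out.

B\"okstedt, Hsiang, and Madsen~\cite{BHM} showed that \eqref{eq:assembly} is injective on the summands with $C=1$ if the groups $H_s(BG;\IZ)$ are finitely generated.
The remaining summands involve the following condition on integers $c\ge1$ and $t\ge0$.
In it, $\zeta_c$ is a primitive $c$-th root of unity, and $K_t(-;\IZ_p)$ denotes the homotopy groups of $p$-completed $K$-theory.
\begin{itemize}
\item[{$[B_{c,t}]$}]
The map $K_t(\IZ[\zeta_c])\to\prod_{p}K_t(\IZ_p\otimes\IZ[\zeta_c];\IZ_p)$, with the product taken over all primes, becomes injective after tensoring with~$\IQ$.
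\end{itemize}

\begin{maintheorem}[L\"uck-Reich-Rognes-Varisco {\cite[Theorem~1.13]{LRRV}}]
\label{main}
Suppose that every finite cyclic subgroup $C$ of~$G$ satisfies:
\begin{itemize}
\item[{$[A]$}] $H_s(BZ_GC;\IZ)$ is finitely generated for all $s\ge1$;
\item[{$[B]$}] $[B_{|C|,t}]$ holds for all $t\ge0$.
\end{itemize}
Then the map~\eqref{eq:assembly} is injective for all~$n$.
\end{maintheorem}

We prove a sharper statement, in which each summand has its own hypothesis.

\begin{technicaltheorem}
\label{technical}
Let $G$ be a group, let $n\ge0$, and let $P$ be a set of pairs $((C),t)$ indexing summands in~\eqref{eq:assembly}.
Suppose that every pair in~$P$ with $t\ge1$ satisfies:
\begin{itemize}
\item[{$[A']$}] each element of infinite order in $H_{n-t}(BZ_GC;\IZ)$ has nonzero image under some homomorphism to~$\IZ$;
\item[{$[B']$}] $[B_{d,t}]$ holds for all divisors $d$ of~$|C|$.
\end{itemize}
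Then \eqref{eq:assembly} is injective on the sum of the summands indexed by~$P$.
\end{technicaltheorem}

We conclude the introduction by comparing the two proofs.
The original one, which is the only earlier proof known to us, first establishes splitting theorems for the assembly maps of topological Hochschild homology and of a homotopy limit built from its fixed points.
This takes a point-set model of the Adams isomorphism~\cite{RV} and a theorem on commuting homotopy limits with smash products~\cite{LRV}.
It then constructs Mackey structures on the associated equivariant homology theories, in order to compare them by Chern characters.
We need none of these steps, and we do not recover those splitting theorems.
In their place we evaluate on a single cohomology class, whose construction in Section~\ref{COCYCLES} is elementary.

The deep inputs are the same in both proofs: Waldhausen's linearization theorem~\cite{Waldhausen}, the description of topological cyclic homology with spherical coefficients~\cite{BHM}, which we use in the form given by Nikolaus and Scholze~\cite{NS}, and a theorem of Hesselholt and Madsen~\cite{HM}.
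Our treatment of $t=0$ and of finite cyclic groups adapts~\cite[Section~16]{LRRV}, but no result of that paper is assumed.

The idea of testing an assembly map against cyclic cocycles made from group cocycles goes back to the work of Connes and Moscovici on the Novikov Conjecture~\cite{CM}.
The decomposition of cyclic homology by conjugacy classes is Burghelea's~\cite{Burghelea}, and L\"uck and Reich~\cite{LR} used it to detect summands with $t=0$ for various coefficient rings.
Moselle~\cite{Moselle} recently used the framework of~\cite{NS} to reprove a related result, the assembly theorem for topological cyclic homology and the family of cyclic subgroups.

\section{Discussion of the assumptions}
\label{ASSUMPTIONS}

Condition~$[A']$ holds whenever the quotient of the homology group by its torsion is free abelian, however large the torsion may be.
In particular it holds for~$H_0$, for finitely generated groups, and for the almost finitely generated groups of~\cite{LRRV}.
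Since subgroups of finite cyclic groups are finite cyclic, Theorem~\ref{technical} therefore implies both Theorem~\ref{main} and its refinement \cite[Theorem~1.16]{LRRV}.
By the universal coefficient theorem, $[A']$ says that the classes in $H^{s}(BZ_GC;\IZ)$ separate the points of $H_{s}(BZ_GC;\IQ)$ for $s=n-t$.
This is the form in which we use it.

Condition~$[B_{c,t}]$ is a weak form of conjectures of Leopoldt and Schneider; see~\cite[Sections 2 and~18]{LRRV}.
We have nothing to add to that discussion.
For Theorem~\ref{Whitehead} we need the following known case.

\begin{lemma}
\label{B1}
Condition $[B_{c,1}]$ holds for all~$c$.
\end{lemma}

\begin{proof}
Fix a prime~$p$.
By~\cite{BMS} we have $K_1(\IZ[\zeta_c])=\IZ[\zeta_c]^\times$, and this group embeds in $U=(\IZ_p\otimes\IZ[\zeta_c])^\times=K_1(\IZ_p\otimes\IZ[\zeta_c])$.
The group~$U$ is the product of a finite group and a finitely generated $\IZ_p$-module.
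So the map $U\to\operatorname{Ext}(\IZ/p^\infty,U)\subseteq K_1(\IZ_p\otimes\IZ[\zeta_c];\IZ_p)$ has finite kernel.
\end{proof}

\section{Strategy of the proof and outline}
\label{STRATEGY}

In this section we state three results and deduce Theorem~\ref{technical} from them.

Let $\IT$ be the circle group, let $LG\simeq\operatorname{map}(\IT,BG)$ be the realization of the cyclic nerve of~$G$, and let $YG=(LG)_{h\IT}$ be its Borel construction.
Then $H^*(YG;\IZ)$ is the integral cyclic cohomology of~$\IZ[G]$.
Both spaces have one component, $L_gG$ or~$Y_gG$, for each conjugacy class of elements $g\in G$.
The construction that defines~$\mu_C$ in $K$-theory also gives a map
\[
\mu_C\colon BZ_GC\times YC\longrightarrow YG\,,
\]
which sends $BZ_GC\times Y_hC$ into~$Y_hG$; see Subsection~\ref{PRODUCTS}.
Let $e$ be a generator of $H^2(B\IT;\IZ)$.
For $g\in C$ and $j\ge0$, let $e_g^j\in H^{2j}(YC;\IZ)$ be the class that is the pullback of~$e^j$ on~$Y_gC$ and zero on all other components.
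Finally, put $\IA=\bigl(\prod_p\IZ_p\bigr)_\IQ$.

\begin{theorem}[Pairing Theorem]
\label{pairing}
For $n\ge1$ there are biadditive pairings
\[
\pair{-}{-}\colon H^{n-1}(YG;\IZ)\times K_n(\IZ[G])_\IQ\longrightarrow\IA\,,
\]
natural in~$G$, with the following property.
Suppose that $\mu_C^*\xi=\sum_iu_i\times\eta_i$ is a finite sum of cross products.
If $a\in H_s(BZ_GC;\IQ)$ and $y\in K_t(\IZ[C])_\IQ$, with $s+t=n$ and $t\ge1$, then
\begin{equation}
\label{eq:product}
\pair{\xi}{\mu_C(a\otimes y)}=\pm\sum_iu_i(a)\,\pair{\eta_i}{y}\,.
\end{equation}
The sign depends only on $s$ and~$t$, and terms with $\deg u_i\ne s$ are read as zero.
\end{theorem}

The next result concerns the particular pairing that we construct.

\begin{theorem}[Detection Theorem]
\label{detection}
Let $C$ be a finite cyclic group and $t\ge1$, and assume $[B_{d,t}]$ for all divisors $d$ of~$|C|$.
If $y\in\Theta_CK_t(\IZ[C])_\IQ$ is not zero, then $t=2j+1$ is odd and $\pair{e_g^j}{y}\ne0$ for some generator $g$ of~$C$.
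\end{theorem}

\begin{theorem}[Extension Theorem]
\label{extension}
Let $g\in G$ have finite order~$c$, and put $C=\langle g\rangle$.
For all $u\in H^s(BZ_GC;\IZ)$ and $j\ge0$ there is a class $\xi\in H^{s+2j}(YG;\IZ)$ that vanishes outside~$Y_gG$ and satisfies
\[
\mu_C^*\xi=c^s\sum_{w\in W_GC}w^*u\times w^*e_g^j\,.
\]
\end{theorem}

These are proved in Sections \ref{TRC}, \ref{DETECTION}, and~\ref{COCYCLES}, respectively.

\begin{proof}[Proof of Theorem~\ref{technical}]
Let $x=(x_{C,t})$ be supported on~$P$ and lie in the kernel of~\eqref{eq:assembly}.

We first treat $t=0$.
By Swan's theorem~\cite{Swan}, $K_0(\IZ[C])_\IQ$ is spanned by the free module of rank one, and $\Theta_C$ annihilates this class unless $C=1$.
So only $x_{1,0}\in H_n(BG;\IQ)$ can be nonzero.
The Dennis trace $K_*(\IZ[G])\to H_*(LG;\IZ)$ comes from a natural transformation of functors on groupoids~\cite{LR}, and hence commutes with the maps~$\mu_C$.
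It kills the image of each summand with $t\ge1$, because $H_t(LC;\IQ)=0$.
On $H_n(BG;\IQ)$ it gives the map induced by the inclusion of the component $BG\simeq L_1G\subseteq LG$, which is injective.
Hence $x_{1,0}=0$.

Now suppose that $x\ne0$.
Choose $x_{C,t}\ne0$ with $c=|C|$ as large as possible, and put $s=n-t$ and $W=W_GC$.
Since $W$ is finite, $x_{C,t}$ is represented by a nonzero $W$-invariant element
\[
\tilde x=\sum_ia_i\otimes y_i\in H_s(BZ_GC;\IQ)\otimes_\IQ\Theta_CK_t(\IZ[C])_\IQ\,,
\]
where we may take the $y_i$ linearly independent and $a_1\ne0$.
By~$[A']$ there is $u\in H^s(BZ_GC;\IZ)$ with $u(a_1)\ne0$.
Then $y=\sum_iu(a_i)y_i$ is not zero.
By Theorem~\ref{detection} we have $t=2j+1$ and $\pair{e_g^j}{y}\ne0$ for some generator $g$ of~$C$.
Let $\xi\in H^{n-1}(YG;\IZ)$ be the class that Theorem~\ref{extension} provides for $g$, $u$, and~$j$.

We pair $\xi$ with the image of each nonzero component of~$x$, using~\eqref{eq:product}.
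If $x_{D,t'}\ne0$ and $(D)\ne(C)$, then $|D|\le c$ implies that $D$ contains no conjugate of~$g$.
Thus $\mu_D^*\xi=0$, and this component contributes nothing.
Neither does $x_{C,t'}$ for $t'\ne t$, since $u$ has degree~$s$.
Since $\tilde x$ is invariant, the remaining contribution is
\[
\pair{\xi}{\mu_C(\tilde x)}
=\pm c^s\sum_{w\in W}\sum_iu(wa_i)\,\pair{e_g^j}{wy_i}
=\pm c^s\,|W|\,\pair{e_g^j}{y}\ne0\,.
\]
This contradicts the assumption that $x$ lies in the kernel.
\end{proof}

\begin{remark}
One source of difficulty in~\cite{LRRV} is that the projection of topological Hochschild homology onto a set of conjugacy classes need not respect the cyclotomic structure; see~\cite[Warning~7.13]{LRRV}.
Here that structure is used only to define the pairing, on all of~$YG$ at once.
A component is singled out afterwards, by the choice of~$\xi$, and $\xi$ does not have to be compatible with anything.
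\end{remark}

\section{Conventions}

\subsection{Spectra}
We write $X^\wedge=\prod_pX^\wedge_p$ for the profinite completion of a spectrum~$X$.
If the groups $\pi_*X$ are finitely generated, then $\pi_*(X^\wedge)=\pi_*X\otimes\prod_p\IZ_p$.
All $K$-theory spectra are connective.

\subsection{Cyclic nerves}
\label{CN}
A group is regarded as a groupoid with one object.
For a small groupoid~$\CG$, let $L\CG$ be the realization of its cyclic nerve, whose $q$-simplices are the closed chains of $q+1$ composable arrows.
Put $Y\CG=(L\CG)_{h\IT}$, so that $Y1=B\IT$.
The functor~$L$ preserves finite products and takes equivalences to homotopy equivalences.
For a group~$G$ and $g\in G$ with centralizer~$\Gamma$, we have $L_gG\simeq B\Gamma$, and the inclusion induces an equivalence $L_g\Gamma\to L_gG$; see~\cite{Burghelea}.
As this map is $\IT$-equivariant, $Y_g\Gamma\to Y_gG$ is an equivalence as well.

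\subsection{Products and assembly maps}
\label{PRODUCTS}
Let $\E$ be a functor from small groupoids to spectra that preserves equivalences.
It takes isomorphic functors to homotopic maps, so inner automorphisms of a group~$G$ act on~$\E(G)$ by maps homotopic to the identity.

For a group~$\Gamma$, let $\CE\Gamma$ be the groupoid with set of objects~$\Gamma$ and exactly one arrow between any two objects.
Right translation is a free $\Gamma$-action on~$\CE\Gamma$ with quotient~$\Gamma$.
Given a second group~$H$, the projection to~$H$ and the quotient map define
\[
\mu\colon B\Gamma_+\wedge\E(H)\xleftarrow{\ \simeq\ }\E(\CE\Gamma\times H)_{h\Gamma}\longrightarrow\E(\Gamma\times H)\,,
\]
naturally in $\Gamma$, $H$, and~$\E$.
The space $L\CE\Gamma$ is contractible, and $\Gamma$ acts freely on it with quotient~$L_1\Gamma$.
So for $\E=\Sus L$ the map~$\mu$ is induced by the $\IT$-map $B\Gamma\times LH\simeq L_1\Gamma\times LH\subseteq L(\Gamma\times H)$, with trivial action on~$B\Gamma$.
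Similarly, for $\E=\Sus Y$ it is induced by equivalences
\begin{equation}
\label{eq:components}
\mu\colon B\Gamma\times Y_hH\xrightarrow{\ \simeq\ }Y_{(1,h)}(\Gamma\times H)\,.
\end{equation}

Now let $C\le G$ be finite cyclic and $\Gamma=Z_GC$.
Composing $\mu$ with the map induced by the multiplication $\Gamma\times C\to G$ gives
\[
\mu_C\colon B\Gamma_+\wedge\E(C)\longrightarrow\E(G)\,.
\]
This map is natural in~$\E$ and equivariant for the conjugation action of~$N_GC$.
Since $\pi_*(\Sus B\Gamma)_\IQ=H_*(B\Gamma;\IQ)$, for $\E=\K(\IZ[-])$ it gives the map~$\mu_C$ of the introduction.

To compare this with the usual description of~\eqref{eq:assembly}, recall that the Chern character of~\cite[Section~4]{Lueck} is defined on the summand of~$C$ through the $G$-space $E\Gamma\times_\Gamma G/C$, where $\Gamma$ acts on~$G/C$ by right translation.
The formulas $\gamma\mapsto\gamma C$ and $(\gamma\to\gamma',h)\mapsto\gamma'\gamma^{-1}h$ give a $\Gamma$-equivariant equivalence from $\CE\Gamma\times C$ to the action groupoid of~$G/C$.
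Under this equivalence the assembly map of that $G$-space is~$\mu_C$.

\section{Cyclic cocycles}
\label{COCYCLES}

In this section we construct the classes~$\xi$.
No assumption on~$G$ is needed.

\begin{proof}[Proof of Theorem~\ref{extension}]
Put $\Gamma=Z_GC$, and let $q\colon\Gamma\to\Gamma/C$ be the quotient map.
In the Lyndon-Hochschild-Serre spectral sequence of this extension, the groups $H^a(\Gamma/C;H^b(C;\IZ))$ with $b>0$ are annihilated by~$c$.
The cokernel of~$q^*$ in degree~$s$ has a filtration whose $s$ quotients are subquotients of such groups.
Hence $c^su=q^*v$ for some $v\in H^s(B(\Gamma/C);\IZ)$.

The multiplication $\Gamma\times C\to\Gamma$ followed by~$q$ is the homomorphism $(\gamma,h)\mapsto q(\gamma)$.
The naturality of~$\mu$ therefore gives a homotopy commutative diagram
\[
\begin{tikzcd}
B\Gamma\times Y_gC\arrow[r]\arrow[d]
&Y_g\Gamma\arrow[r,"\simeq"]\arrow[d,"Yq"]
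&Y_gG\\
B(\Gamma/C)\times B\IT\arrow[r,"\mu","\simeq"']
&Y_1(\Gamma/C)\,.
\end{tikzcd}
\]
The top row is the restriction of~$\mu_C$, and the left-hand map is induced by $q$ and $C\to1$.
The two equivalences come from Subsection~\ref{CN} and~\eqref{eq:components}.
Use them to transport $v\times e^j$ to a class on~$Y_gG$, and extend this class by zero to obtain~$\xi$.
By the diagram, $\mu_C^*\xi$ equals $c^su\times e_g^j$ on $B\Gamma\times Y_gC$.

On $B\Gamma\times Y_hC$ the class $\mu_C^*\xi$ vanishes unless $h$ is conjugate to~$g$ in~$G$.
In that case $h$ generates~$C$, so the conjugating element lies in~$N_GC$.
Thus these~$h$ form a single free $W_GC$-orbit.
Finally, $\mu_C^*\xi$ is $W_GC$-invariant, because inner automorphisms act trivially on $H^*(YG;\IZ)$.
It is therefore the sum of the translates of $c^su\times e_g^j$.
\end{proof}

\section{The cyclotomic trace map and the pairing}
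\label{TRC}

The goal of this section is to prove Theorem~\ref{pairing}.

For a small groupoid~$\CG$, let $\IS[\CG]$ be the spectral category with the same objects and with morphism spectra $\Sus\CG(x,x')$.
The linearization map $\K(\IS[\CG])\to\K(\IZ[\CG])$ is natural in~$\CG$, and it is a rational equivalence by~\cite[Proposition~2.2]{Waldhausen}.
We use it to identify the rational $K$-groups of $\IS[G]$ and~$\IZ[G]$.

The cyclotomic trace $\K\to\TC$ of~\cite{BHM} is a natural transformation of additive functors on small stable $\infty$-categories; see~\cite{BGT,HN}.
We apply it to the category of perfect $\IS[\CG]$-modules, whose topological Hochschild homology agrees with that of~$\IS[\CG]$ as a cyclotomic spectrum, by Morita invariance~\cite{BM}.
Putting $\TCh(\CG)=\prod_p\TC(\IS[\CG];p)^\wedge_p$, we get a natural transformation
\[
\trc\colon\K(\IS[\CG])\longrightarrow\TCh(\CG)\,.
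\]

We need one result about topological cyclic homology.
Let $X$ be a bounded below spectrum with $\IT$-action, and let $\psi\colon X\to X^{hC_p}$ be a $\IT$-map, where $\IT\cong\IT/C_p$ acts on the target.
The composite $X\to X^{hC_p}\to X^{tC_p}$ makes $X$ a $p$-cyclotomic spectrum, and $\psi$ is called a Frobenius lift.
After $p$-completion, $\TC(X;p)$ is then the fiber of
\[
X^{h\IT}\xrightarrow{\ \id-\psi^{h\IT}\ }X^{h\IT}\xrightarrow{\ \can\ }X^{t\IT}\,.
\]
The fiber of $\can$ is $\Sigma X_{h\IT}$, so $\id-\psi^{h\IT}$ induces a map $\rho_p$ between the two fibers, naturally in~$(X,\psi)$.
By~\cite[Proposition~IV.3.4]{NS} this map fits into a cartesian square
\begin{equation}
\label{eq:square}
\begin{tikzcd}
\TC(X;p)^\wedge_p\arrow[r,"\rho_p"]\arrow[d]
&(\Sigma X_{h\IT})^\wedge_p\arrow[d]\\
X^\wedge_p\arrow[r,"\id-\psi"']
&X^\wedge_p\,.
\end{tikzcd}
\end{equation}
For spherical group rings this square is due to~\cite[Theorem~5.17]{BHM}.

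\begin{proposition}
\label{rho}
There is a natural transformation $\rho\colon\TCh(\CG)\to\Sigma(\Sus Y\CG)^\wedge$ of functors on small groupoids.
For a finite cyclic group~$C$ it induces isomorphisms on $\pi_t(-)_\IQ$ for all $t\ge1$.
\end{proposition}

\begin{proof}
The cyclic bar construction of~$\IS[\CG]$ is the suspension spectrum of the cyclic nerve of~$\CG$.
Thus $X=\THH(\IS[\CG])$ is $\Sus L\CG$.
Its cyclotomic Frobenius is induced by the Tate diagonal in each simplicial degree, and on a suspension spectrum the Tate diagonal is induced by the diagonal of the space.
So the Frobenius lifts to the map $X\to X^{hC_p}$ given by the $\IT$-map $L\CG\to(L\CG)^{C_p}$ that repeats each closed chain of arrows $p$ times.
This is the argument of~\cite[Lemma~IV.3.1]{NS}, where it is written for monoids.
It involves no choice of an object and is natural in~$\CG$; compare also~\cite[Section~3]{AMR}.
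Since $X_{h\IT}=\Sus Y\CG$, we can define $\rho=\prod_p\rho_p$.

Now let $\CG=C$.
The product of the squares~\eqref{eq:square} is cartesian, and gives an exact sequence
\[
\pi_{t+1}X^\wedge\longrightarrow\pi_t\TCh(C)\longrightarrow\pi_tX^\wedge\oplus\pi_{t-1}(\Sus YC)^\wedge\longrightarrow\pi_tX^\wedge\,.
\]
The space $LC$ is a finite union of copies of~$BC$.
Hence $\pi_0X$ is finitely generated, and $\pi_tX$ and $\pi_tX^\wedge$ are finite for $t\ge1$.
The second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairing}]
A class $\xi\in H^{n-1}(YG;\IZ)$ is a map $\Sus YG\to\Sigma^{n-1}H\IZ$.
Its completion gives the last of the homomorphisms
\[
K_n(\IS[G])_\IQ\xrightarrow{\ \trc\ }\pi_n\TCh(G)_\IQ\xrightarrow{\ \rho\ }\bigl(\pi_{n-1}(\Sus YG)^\wedge\bigr)_\IQ\xrightarrow{\ \xi^\wedge\ }\IA\,.
\]
We define $\pair{\xi}{-}$ to be the composite, and we use the same notation for its factorization through $\pi_n\TCh(G)_\IQ$.
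The pairing is biadditive and natural in~$G$.

Both sides of~\eqref{eq:product} are $\IQ$-linear in~$a$, so we may assume that $a$ is represented by a map of spectra $S^s\to\Sus BZ_GC$.
Together with~$\mu_C$ this gives a map $a_\E\colon\Sigma^s\E(C)\to\E(G)$ for each functor~$\E$ as in Subsection~\ref{PRODUCTS}, naturally in~$\E$.
The maps $a_\E$ therefore commute with linearization, with~$\trc$, with~$\rho$, and with the completion map $\Sus Y\to(\Sus Y)^\wedge$.
The last point means that $a_\E$ for $(\Sus Y)^\wedge$ is the completion of $a_\E$ for~$\Sus Y$.
For $\E=\Sus Y$, the composite $\xi\circ a_\E$ is the slant product of $\mu_C^*\xi$ with~$a$, which is $\pm\sum_iu_i(a)\eta_i$.
This proves~\eqref{eq:product}.
\end{proof}

\section{Proof of the Detection Theorem}
\label{DETECTION}

In this section $C$ is a cyclic group of order~$c$, and $t\ge1$.
We first compute the target of the trace and then show that the trace is injective.

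\begin{lemma}
\label{coordinates}
If $t$ is even, then $\pi_t\TCh(C)_\IQ=0$.
If $t=2j+1$, then
\[
\pi_t\TCh(C)_\IQ\longrightarrow\prod_{g\in C}\IA\,,\qquad z\longmapsto\bigl(\pair{e_g^j}{z}\bigr)_{g\in C}
\]
is an isomorphism.
\end{lemma}

\begin{proof}
Each map $Y_gC\to B\IT$ has homotopy fiber~$BC$.
So $YC$ has finitely generated homology groups, and the classes $e_g^j$ form a basis of $H^*(YC;\IQ)$.
By Proposition~\ref{rho} we have $\pi_t\TCh(C)_\IQ\cong H_{t-1}(YC;\IQ)\otimes_\IQ\IA$, and the claim follows.
\end{proof}

\begin{lemma}
\label{injective}
If $[B_{d,t}]$ holds for all divisors $d$ of~$c$, then the map $\trc\colon K_t(\IS[C])_\IQ\to\pi_t\TCh(C)_\IQ$ is injective.
\end{lemma}

\begin{proof}
Let $M=\prod_{d\mid c}\IZ[\zeta_d]$ be the maximal order of~$\IQ[C]$.
The primitive idempotents of~$\IQ[C]$ lie in $\frac1c\IZ[C]$, so $I=cM$ is an ideal of finite index in both $\IZ[C]$ and~$M$.
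An ideal~$I$ for which $I_\IQ$ is a unital ring satisfies excision in rational $K$-theory~\cite{Charney,SW}, and the positive $K$-groups of a finite ring are finite~\cite[Proposition~IV.1.16]{Weibel}.
The Mayer-Vietoris sequence thus shows that $K_t(\IZ[C])_\IQ\to K_t(M)_\IQ$ is injective.

Now consider the commutative diagram
\[
\begin{tikzcd}
K_t(\IS[C])\arrow[r]\arrow[d,"\trc"']
&K_t(M)\arrow[r]
&\prod_pK_t(\IZ_p\otimes M;\IZ_p)\arrow[d,"\trc"]\\
\pi_t\TCh(C)\arrow[rr]
&&\prod_p\pi_t\TC(\IZ_p\otimes M;p)^\wedge_p\,.
\end{tikzcd}
\]
The first map in the top row is rationally injective by the previous paragraph, and the second by assumption.
For a $\IZ_p$-algebra that is finitely generated as a $\IZ_p$-module, the $p$-completed trace is an isomorphism in all nonnegative degrees~\cite[Theorem~D]{HM}.
So the right-hand map is an isomorphism, and the left-hand map is rationally injective.
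\end{proof}

\begin{proof}[Proof of Theorem~\ref{detection}]
The two lemmas show that $\trc(y)\ne0$ and that $t=2j+1$ is odd.

For a finite $C$-set~$S$, smashing with~$S_+$ and using the diagonal action is an exact endofunctor of the category of perfect $\IS[C]$-modules.
This makes $K_t(\IS[C])$ and $\pi_t\TCh(C)$ into $A(C)$-modules, and the trace and the linearization map are $A(C)$-linear.
For a proper subgroup~$D$, the restriction of $\Theta_C$ to~$A(D)_\IQ$ is zero.
The projection formula $S_+\wedge\ind_D^CN\simeq\ind_D^C(S_+\wedge N)$ therefore gives $\Theta_C\circ\ind_D^C=0$, where $\ind_D^C$ is the map on $\pi_t\TCh(-)_\IQ$ induced by the inclusion.

Suppose that $\pair{e_g^j}{y}=0$ for all generators~$g$.
In the coordinates of Lemma~\ref{coordinates}, the map $\ind_D^C$ is extension by zero from $D$ to~$C$.
Every non-generator lies in a proper subgroup.
Applying Lemma~\ref{coordinates} to $C$ and to its subgroups, we can thus write $\trc(y)=\sum_{D\ne C}\ind_D^Cz_D$ with $z_D\in\pi_t\TCh(D)_\IQ$.
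But then
\[
\trc(y)=\trc(\Theta_Cy)=\Theta_C\trc(y)=0\,,
\]
a contradiction.
\end{proof}

This completes the proof of Theorems \ref{technical} and~\ref{main}.

\section{Whitehead groups}

It remains to specialize to $n=1$.

\begin{proof}[Proof of Theorem~\ref{Whitehead}]
For $n=t=1$, condition~$[A']$ concerns only~$H_0$, and $[B']$ holds by Lemma~\ref{B1}.
By Theorem~\ref{technical}, the map~\eqref{eq:assembly} is therefore injective for $n=1$ and every group~$G$.
Its part with $t=0$ is the natural map $H_1(BG;\IQ)\to K_1(\IZ[G])_\IQ$, whose cokernel is $\Wh(G)_\IQ$.
It follows that the composite
\[
\bigoplus_{(C)}\IQ\otimes_{\IQ[W_GC]}\Theta_CK_1(\IZ[C])_\IQ\longrightarrow\colim_H\Wh(H)_\IQ\longrightarrow\Wh(G)_\IQ
\]
is injective.
So it suffices to show that the first map is surjective.

If a finite group~$H$ is not cyclic, then $K_1(\IZ[H])_\IQ$ is spanned by elements induced from proper subgroups, by Artin induction~\cite[Lemma~7.2]{LR}.
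If $H=C$ is cyclic, the same holds for $(1-\Theta_C)K_1(\IZ[C])_\IQ$, because $1-\Theta_C$ is a rational combination of the orbits $C/D$ with $D\ne C$.
Surjectivity follows by induction on the order of~$H$.
\end{proof}

\end{document}
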